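\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{mcorol}[mainthm]{Corollary}
\newtheorem{mquestion}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{terminology}[thm]{Terminology}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\fE}{\mathfrak{e}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\SL}{\mathrm{SL}_n}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{\mathrm{loc}}

\title[Typical universal dynamics]{Blenders and homoclinic tangencies leading to typical universal dynamics}
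\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider finite-parameter families of $C^r$ diffeomorphisms, $2\leqslant r\leqslant\infty$, of a closed manifold of dimension $n\geqslant 3$. We exhibit a $C^2$ open set of diffeomorphisms such that Lebesgue almost every member of a generic family in this set is universal: its renormalised iterates are dense among the orientation-preserving embeddings of the $n$-ball. Hence every generically localisable property is Kolmogorov typical in this set, as conjectured by Berger for large $n$. The proof couples a blender with homoclinic tangencies.
\end{abstract}

\maketitle

\section{Introduction}

Newhouse \cite{New} proved that the coexistence of infinitely many sinks is locally generic. A residual set may be negligible in a probabilistic sense, and Pugh and Shub \cite{PS} conjectured that this is the case here: almost every member of a generic finite-parameter family should have finitely many attractors, see also \cite{Pal}. Berger \cite{Ber16,Ber17} refuted this in finite regularity using a parametric version of the blenders of \cite{BD96}. His method was later applied to invariant circles \cite{BR} and to strange attractors \cite{BRo}.

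These results involve finitely many derivatives in the parameter, and they hold in specially chosen open sets of \emph{families}. Berger, Crovisier, and Pujals \cite{BCP21} found open sets of \emph{maps} (local diffeomorphisms of surfaces, $r<\infty$) where a generic family has infinitely many sinks for an open and dense set of parameters. They left open both the full measure statement and the $C^\infty$ case. Behind the study of individual phenomena lies a general question.

\begin{mquestion}\label{q}
Is there an open set of diffeomorphisms in which all the phenomena that can occur robustly in a ball are displayed by almost every member of a generic family?
\end{mquestion}

Berger \cite[Conjecture 1.5]{Ber20} conjectured a positive answer for every $2\leqslant r\leqslant\infty$ and any number of parameters, provided the dimension is large enough. The goal of this paper is to prove this in every dimension $n\geqslant 3$.

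Without parameters, Question~\ref{q} is the problem of \emph{universal dynamics}. Locally generic universal diffeomorphisms were obtained by Bonatti and D\'iaz \cite{BD03} for $r=1$ and $n\geqslant3$, and by Turaev \cite{Tur} for $r\geqslant 2$ and $n=2$. Recently, Mints and Turaev \cite{MT} showed that generic maps in Newhouse domains of any dimension approximate all dynamics of dimension one or two, according to the type of the saddle. Their version for families restricts the parameter to small disks, and does not concern almost every parameter.

One step of our proof resembles the mechanism of Barrientos, D\'iaz, and P\'erez \cite{BDP}. They consider a saddle with a homoclinic tangency that is related to a blender. They obtain a saddle of larger $u$-index whose unstable manifold returns transversely, and close a heterodimensional cycle by placing its strong stable manifold in the superposition region of the blender. We place in such a region a stable manifold \emph{together with its derivatives in the parameter}. This gives as many cycles as we wish, all persisting over a common ball of parameters. We convert them into tangencies, and study periodic orbits that follow each of these connections once.

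There are two main difficulties. First, the family is arbitrary, so it may move all the leaves of a given blender in the same direction. We cancel such drifts, order by order, using a saddle with a negative central multiplier. Second, we need periodic orbits whose return map is the identity in all $n$ directions over a whole cube of parameters, although the Jacobians of the saddles vary. To compensate for this variation we slide the orbit along a heteroclinic curve, which costs only an exponentially small perturbation.

Several ingredients come from elsewhere. The action of a family on jets is from \cite{Ber16,BCP17}, and negative multipliers are used to cancel jets in \cite{BCP21}. The passage from a cycle and a fold to a tangency follows \cite{Ber17}. Permuting eigendirections along transitions goes back to \cite{BDPu}. Rescaling near tangencies and reducing universality to periodic spots follow \cite{GTS,Tur}, and the cancellation of nonlinear terms by composition is in the spirit of \cite{AST}.

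\subsection{Typical universal dynamics}
Let $M$ be a closed manifold of dimension $n\geqslant3$ and $\mathbb B$ the closed unit ball of $\R^n$. Denote by $\mathscr E^r$ the space of orientation-preserving $C^r$ embeddings of $\mathbb B$ into $\R^n$.

\begin{defi}[Universal dynamics]
A \emph{renormalised iterate} of $f\in\mathrm{Diff}^r(M)$ is a map $\iota^{-1}\circ f^N\circ\iota|_{\mathbb B}$, where $N\geqslant1$ and $\iota\colon\R^n\to M$ is a $C^r$ embedding with $f^N(\iota(\mathbb B))\subset\iota(\R^n)$. The map $f$ is \emph{$C^r$ universal} if it has a renormalised iterate in every nonempty open subset of $\mathscr E^r$.
\end{defi}

A \emph{$C^r$ family} in an open set $\mathscr V$ of diffeomorphisms is a $C^r$ map $(a,z)\mapsto f_a(z)$ on $I\times M$, $I=[-1,1]^k$, with $f_a\in\mathscr V$ for all $a$. Families carry the $C^r$ topology. A property is \emph{Kolmogorov typical} in $\mathscr V$ if, for every $k\geqslant0$ and every family in a residual set, it holds for Lebesgue almost every $a\in I$.

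\begin{mainthm}\label{t.A}
There is a nonempty open set $\mathscr V\subset\mathrm{Diff}^2(M)$ such that, for every $2\leqslant r\leqslant\infty$, being $C^r$ universal is Kolmogorov typical in $\mathscr V\cap\mathrm{Diff}^r(M)$.
\end{mainthm}

We state Berger's conjecture in the following form. A property is \emph{openly localisable} if there is a nonempty open set $\mathscr O\subset\mathscr E^r$ such that every diffeomorphism with a renormalised iterate in $\mathscr O$ has the property. A countable conjunction of such properties is \emph{generically localisable}. A universal diffeomorphism has all of them.

\begin{mcorol}\label{c.B}
For every $2\leqslant r\leqslant\infty$, all generically localisable properties are simultaneously Kolmogorov typical in $\mathscr V\cap\mathrm{Diff}^r(M)$.
\end{mcorol}

\begin{remark}[Scope]
The restriction to orientation-preserving models is necessary when $M$ is orientable and its diffeomorphisms preserve orientation. Unlike \cite{Ber16}, we make no claim about \emph{every} parameter. Surface diffeomorphisms and analytic families are not covered.
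\end{remark}

\subsection{Periodic spots}
A family has a \emph{periodic spot} over a set of parameters if there are $N\geqslant1$ and a smooth family of embedded $n$-balls $B_a$ such that $B_a,\dots,f_a^{N-1}(B_a)$ are pairwise disjoint and $f_a^N=\id$ on $B_a$. Here and below, smooth means $C^\infty$. Theorem~\ref{t.A} will follow from the next result.

\begin{mainthm}\label{t.C}
Consider a smooth family in $\mathscr V$, an integer $r\geqslant2$, and $\eta>0$. There is a smooth family, $\eta$-close to it in the $C^r$ topology, that has a periodic spot over each of finitely many disjoint closed cubes whose union covers $I$ up to measure $\eta$.
\end{mainthm}

\begin{terminology}\label{term}
From now on $r\geqslant2$ is a fixed integer, except in Section~\ref{ss.A}, and perturbations are smooth and small in the $C^r$ topology of families. Let $B$ be a closed ball or cube of parameters. A property \emph{can be achieved} over $B$ if, for every $\eta>0$, some $\eta$-perturbation supported over the interior of $B$ has this property over each of finitely many disjoint closed balls or cubes that fill a proportion $1-\eta$ of $B$.

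Such steps can be performed one after another. By Vitali's covering theorem, a property that holds near almost every parameter is achieved. An arbitrarily small perturbation defined over a fixed $B$ can be cut off near $\partial B$, so we omit these cut-offs.
\end{terminology}

\subsection*{Organisation}
In Section~\ref{s.open} we define $\mathscr V$. Section~\ref{s.jets} proves the superposition property for jets. In Section~\ref{s.links} we get persistent cycles and tangencies, and in Section~\ref{s.return} we study their return maps. The theorems are proved in Section~\ref{s.proofs}. Section~\ref{s.app} is an appendix about groups of jets.

\section{Blenders and folds}\label{s.open}

We work in a chart of $M$ with coordinates $z=(z_1,\dots,z_n)=(u,x,s)\in\R\times\R\times\R^{n-2}$ and the maximum norm, and write $v=(u,x)$. The number $\delta>0$ is small, depending only on $n$, and so do the constants in $O(\delta)$.

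\subsection{The open set}
Let
\[
g_0(x)=-0.99\,x,\qquad g_\pm(x)=1.2\,x\mp\tfrac14 .
\]
We begin with three conditions on a diffeomorphism $f$.

\begin{itemize}
\item[\textbf{(C1)}] For $i\in\{0,+,-\}$ there is a map $(A_i,H_i)\colon[-2,2]^n\to\R^2\times\R^{n-2}$, $\delta$-close in $C^2$ to $(v,s)\mapsto((0,g_i(x)),0)$, such that
\[
f(A_i(v,s),s)=(v,H_i(v,s)).
\]
The open sets $D_i=\{(A_i(v,s),s)\colon(v,s)\in(-2,2)^n\}$ have pairwise disjoint closures.

\item[\textbf{(C2)}] There are fixed saddles $Q\in D_0$ of $u$-index two and $P\notin\overline{D_+}$ of $u$-index one. Each has real multipliers of distinct moduli. The vectors $\bq$ and $\bp$ of the logarithms of these moduli, listed in decreasing order, satisfy $\sum_j\bp_j<0<\sum_j\bq_j$.

\item[\textbf{(C3)}] $W^u(P)$ contains a graph $\gamma_P$ over $u\in[-1,1]$ with $|x|,|s|<1$ and slope less than one, whose negative iterates avoid $\overline{D_+}$.
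\end{itemize}

The branches $\pm$ define a $cs$-blender of central dimension one, and the local stable manifold of $Q$ lies in its superposition region. The branch $0$ reverses the central direction.

Let $O\in\{P,Q\}$ and lift $f$ to the bundle of flags. The flag spanned by the first $1,2,\dots$ eigendirections of $O$ is a fixed point that attracts along the fibre. Its unstable manifold is an invariant field of flags $(F^u_j)$ over $W^u(O)$, with $\dim F^u_j=j$. Using $f^{-1}$ we get a field $(F^s_j)$ over $W^s(O)$, with $F^s_j$ of codimension $j$. At a point of $W^u(O)\cap W^s(O')$, let $d_j$ be the determinant of the projection $F^u_j\to TM/F^s_j$. The point has \emph{type $0$} if none of $d_1,\dots,d_{n-1}$ vanishes, and \emph{type $i$} if only $d_i$ vanishes. For instance, a homoclinic point of $P$ of type $1$ is a tangency.

For $z\in W^u(Q)\cap W^s(P)$, let
\[
J(z)=\sum_{t\geqslant0}\log\frac{|\det Df(f^tz)|}{|\det Df(P)|}+\sum_{t<0}\log\frac{|\det Df(f^tz)|}{|\det Df(Q)|}.
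\]

\begin{itemize}
\item[\textbf{(C4)}] The transverse intersection of $W^u(Q)$ and $W^s(P)$ contains disjoint compact arcs $Z_0,\dots,Z_{n-1}$. Their orbits avoid $\overline{D_+}$, and no orbit meets their union twice. For $i\geqslant1$, some interior point of $Z_i$ has type $i$ and is a simple zero of $d_i|_{Z_i}$.

\item[\textbf{(C5)}] All points of $Z_0$ have type $0$. The function $J|_{Z_0}$ has no critical points, and its range has length greater than $|\sum_j\bp_j|+3$.
\end{itemize}

\begin{lem}
There is $f_*\in\mathrm{Diff}^\infty(M)$, supported in the chart, such that \textup{\textbf{(C1)}--\textbf{(C5)}} hold on a $C^2$ neighbourhood $\mathscr V$ of $f_*$.
\end{lem}

\begin{proof}
Take $0<\kappa_n<\dots<\kappa_3\ll\delta$ and $0<\kappa_1<\kappa_3\cdots\kappa_n$. Let $u_0=0$, $u_\pm=\pm\delta/4$, $\epsilon_0=-1$, $\epsilon_\pm=1$, and
\[
A_i=(\epsilon_i\kappa_1u+u_i,\ g_i(x)),\qquad H_i=(\kappa_3z_3+u_i,\ \kappa_4z_4,\dots,\kappa_nz_n).
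\]
Then $Q=0$ and $W^u(Q)\supset[-2,2]^2\times\{0\}$. Let $P=(10,0,\dots,0)$ and
\[
f_*(P+z)=P+\big(2z_1,\tfrac{z_2}{3},\dots,\tfrac{z_n}{n+1}\big),\qquad|z|\leqslant1 .
\]
Map a thin box around $P+[1.2,1.8]e_1$ affinely, preserving orientation, so that this segment goes onto $[-\frac32,\frac32]e_1+\frac12e_3$. This provides $\gamma_P$.

Choose distinct numbers $y_0,\dots,y_{n-1}\in(\frac12,1)$. For $z$ in a small box put
\[
f_*\big(e_1+\tfrac in e_2+z\big)=P+y_ie_2+T^i(z).
\]
Here $T^0$ replaces $z_1$ by $z_1e^{Kz_2}$. For $i\geqslant1$, the map $T^i$ replaces $(z_i,z_{i+1})$ by $(z_{i+1}+\theta z_i,-z_i)$, where $\theta=z_1$ if $i=1$ and $\theta=z_2$ otherwise. The arc $Z_i$ is given by $s=0$ and $T^i_1=0$, and the $d_j$ are the leading principal minors of $DT^i$. So \textbf{(C4)} holds. As $J=Kz_2+\mathrm{const}$ on $Z_0$, condition \textbf{(C5)} holds if $K$ is large and the box is thin in the other directions.

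We have prescribed orientation-preserving embeddings of finitely many disjoint boxes with disjoint images. By the disk theorem \cite{Palais}, they extend to a compactly supported diffeomorphism of $\R^n$.

Compact parts of the invariant manifolds, of the fields of flags, and of the function $J$ vary continuously in $C^1$ when $f$ varies in $C^2$. Hence the conditions persist.
\end{proof}

For a smooth family in $\mathscr V$, all these objects depend smoothly on the parameter. The orbits considered below stay in the chart, where $f$ preserves orientation.

\subsection{Graph transforms}
Let $f\in\mathscr V$ be smooth and $S=[-1,1]^{n-2}$. A \emph{disk} is a smooth map $\varphi\colon S\to\R^2$ with $|\varphi(0)|<\frac32$ whose first and second derivatives are bounded by one. We identify it with the graph $v=\varphi(s)$. Let $\ell(\varphi)$ be the $x$-component of $\varphi(0)$, and let $e$ be the constant map $(0,1)$. The preimage of $\varphi$ along the branch $i$ is the graph $G_i\varphi\subset D_i$ given by
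\begin{equation}\label{e.G}
G_i\varphi(s)=A_i(\varphi(\psi(s)),s),\qquad\psi(s)=H_i(\varphi(\psi(s)),s).
\end{equation}
By \textbf{(C1)}, $\psi=O(\delta)$ and $G_i\varphi=(0,g_i(\ell(\varphi)))+O(\delta)$ in $C^2$. The derivative of $G_i$ at $\varphi$ is the operator
\begin{equation}\label{e.L}
\cL_i\xi=\mathsf M\cdot\xi\circ\psi,\qquad
\mathsf M=\partial_vA_i\,(\mathrm{Id}-D\varphi\,\partial_vH_i)^{-1}=\mathrm{diag}(0,g_i')+O(\delta),
\end{equation}
where the estimate holds in $C^1$. In particular, $G_0$ contracts the $C^0$ distance. Its fixed disk $\varphi_Q$ is a local stable manifold of $Q$.

For a word $w=w_1\dots w_t$, let $G_w=G_{w_t}\circ\dots\circ G_{w_1}$. The word is \emph{admissible} for $\varphi$ if $\varphi$ and all its successive images have norm less than $\frac54$ at $s=0$. Let $\Phi$ be the set of images of $\varphi_Q$ by admissible words.

A derivative of order $t\geqslant2$ of $G_i\varphi$ equals $O(\delta)D^t\varphi\circ\psi$ plus terms involving lower derivatives. Hence $\Phi$ is bounded in every $C^t$. By interpolation, $G_0^j\to\varphi_Q$ uniformly on $\Phi$ in every $C^t$.

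Let $\cL_w$ be the derivative of $G_w$ at $\varphi\in\Phi$. We call $\mu_w=\ell(\cL_we)$ the \emph{multiplier} of $w$ at $\varphi$.

\begin{lem}\label{l.rank}
Let $\varepsilon=10^{-4}$. For each $t\geqslant1$ the space $C^t(S,\R^2)$ has an equivalent norm, dominating the $C^0$ norm, such that $\|e\|=\|\ell\|=1$ and, for all $\varphi\in\Phi$ and admissible words,
\[
\|\cL_w-\mu_w\,e\otimes\ell\|\leqslant\varepsilon|\mu_w|,\qquad
\Big|\frac{\mu_{ww'}}{\mu_w\mu_{w'}}-1\Big|\leqslant\varepsilon,\qquad|\mu_i-g_i'|\leqslant\varepsilon .
\]
Here $\mu_{w'}$ is evaluated at $G_w\varphi$.
\end{lem}

\begin{proof}
Put $\|\xi\|=\sum_{j\leqslant t}b_j\sup|D^j\xi|$ with $b_0=b_1=1$. The derivative $D^j(\cL_i\xi)$ equals $O(\delta)D^j\xi\circ\psi$ plus lower derivatives of $\xi$ with bounded coefficients. If $b_2,b_3,\dots$ decrease fast enough, then \eqref{e.L} gives $\|\cL_i-g_i'\,e\otimes\ell\|=O(\delta)$.

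Thus $\cL_i$ maps the cone $\|\xi-\ell(\xi)e\|\leqslant|\ell(\xi)|$ into the analogous cone of aperture $O(\delta)$. The same holds for its adjoint and the cone around $\ell$. Therefore $\ell\circ\cL_w=\mu_w(\ell+O(\delta))$, and for $\|\xi\|\leqslant\frac14$,
\[
\cL_w(e+\xi)=\mu_w\big((1+\ell(\xi))e+O(\delta)\big).
\]
Subtracting the case $\xi=0$ gives the first inequality with $O(\delta)$ in place of $\varepsilon$. The other two follow.
\end{proof}

\section{The superposition property for jets}\label{s.jets}

Fix a smooth family in $\mathscr V$ and a parameter $b$. Admissibility and multipliers refer to $f_b$. For an infinite word $\omega$ that is admissible for $\varphi_Q$, the family of disks $\varphi_t(a,\cdot)=G_{\omega_1\dots\omega_t}\varphi_Q(a,\cdot)$ is defined for $a$ near $b$. The goal of this section is the following result, which needs no perturbation and no genericity.

\begin{prop}\label{p.jets}
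There are infinitely many admissible infinite words $\omega$ that start with $+$, have bounded runs of zeros, and satisfy the following.
\begin{itemize}
\item[(a)] The derivatives of order at most $r$ of $\varphi_t$ in $(a,s)$ are bounded on $\{b\}\times S$, uniformly in $t$.
\item[(b)] There are $C>0$ and $\lambda>1$ with $|\mu_{\omega_1\dots\omega_{t+t'}}|\geqslant C\lambda^{t'}|\mu_{\omega_1\dots\omega_t}|$ for all $t,t'$.
\item[(c)] Arbitrarily long initial segments of $\omega$ can be continued by symbols $\pm$ to admissible infinite words satisfying \textup{(b)} with uniform constants.
\end{itemize}
\end{prop}

\subsection{States}
List the multi-indices $\alpha_1,\alpha_2,\dots$ of degrees $1,\dots,r$ by nondecreasing degree. To a family of disks $\varphi$ we associate $\xi_j=\partial_a^{\alpha_j}(\varphi-\varphi_Q)|_{a=b}$. We measure $\xi_j$ with the norm of Lemma~\ref{l.rank} on $C^{r+1-|\alpha_j|}$. A \emph{state of level $j$} is a tuple $(\varphi,\xi_1,\dots,\xi_j)$ with $\varphi\in\Phi$, where $\Phi$ carries the $C^{r+1}$ distance. We write it as $(y,\xi)$, with $y$ of level $j-1$. Differentiating \eqref{e.G}, we get an action on states,
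\begin{equation}\label{e.affine}
G_w(y,\xi)=(G_wy,\ \cL_w\xi+c_w(y)).
\end{equation}
The term $c_w$ only involves derivatives $\partial_a^\alpha D_s^t\varphi$ with $\alpha$ preceding $\alpha_j$ and $|\alpha|+t\leqslant|\alpha_j|$. So it is continuous, and bounded on bounded sets.

The state $o=(\varphi_Q,0,\dots,0)$ is fixed by $G_0$, and $\|\cL_0\|\leqslant0.995$. By induction on the level,
\begin{equation}\label{e.conv}
G_0^t\to o\quad\text{uniformly on bounded sets of states.}
\end{equation}
A state is \emph{reachable} if it is the image of $o$ by an admissible word. Given radii $R_1,\dots,R_j$, define
\[
\bB_j=\{|\varphi(0)|\leqslant1,\ \|\xi_i\|\leqslant R_i\},\qquad
\bB_j^+=\{|\varphi(0)|<1.02,\ \|\xi_i\|<R_i+1\}.
\]

\begin{lem}\label{l.blocks}
There are radii such that at each level $j$ we have $G_0\bB_j\subset\bB_j$, $G_+o\in\bB_j$, and the following holds for some $L_j$. Every reachable state in $\bB_j^+$ is sent into $\bB_j$ by an admissible word $w$ of length at most $L_j$ with $2\leqslant|\mu_w|\leqslant3$.
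\end{lem}

We call these words \emph{blocks} of level $j$.

\begin{proof}
At level $0$, apply $G_+$ if $\ell(\varphi)\geqslant0$ and $G_-$ otherwise. Four such steps form a block. This is the covering property of the blender.

Assume the lemma at level $j-1$. In this proof, ``block'' refers to that level. Let $K$ bound $\|c_w(y)\|$ over all blocks. If $w$ is a concatenation of $t$ blocks, then Lemma~\ref{l.rank} gives $|\mu_w|\geqslant1.9^t$. Summing a geometric series, we also get
\begin{equation}\label{e.chain}
\|c_w(y)\|\leqslant2K|\mu_w|.
\end{equation}

Put $K_1=400(K+1)$. A \emph{kick} is an admissible word $w_*$ such that $G_{w_*}o=(y_*,\xi_*)$ satisfies
\[
y_*\in\bB_{j-1}^+,\qquad K_1<\|\xi_*\|<2|\ell(\xi_*)|.
\]
If kicks exist, we fix one. We then take $R=R_j$ large. The two inclusions in the lemma hold for large $R$. Let $(y,\xi)\in\bB_j^+$ be reachable.

\smallskip
\noindent\emph{Case 1: there are no kicks.}
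Apply a block, and let $\xi'$ be the new last coordinate. Then $\|\xi'-\ell(\xi')e\|\leqslant6\varepsilon\|\xi\|+2K$. The new state is reachable and does not come from a kick. Hence either $\|\xi'\|\leqslant K_1$ or $\|\xi'\|\leqslant12\varepsilon\|\xi\|+4K$. In both cases $\|\xi'\|\leqslant R$.

\smallskip
\noindent\emph{Case 2: $|\ell(\xi)|\leqslant R/10$.}
A block gives $\|\xi'\|\leqslant3(R/10+\varepsilon(R+1))+K\leqslant R$.

\smallskip
\noindent\emph{Case 3: there is a kick and $|\ell(\xi)|>R/10$.}
Consider the words $0^tw_*$, with multipliers $\mu(t)$. Apply \eqref{e.conv} to $(y,0)$ and use the continuity of $G_{w_*}$ at $o$. We get $t_0$, independent of $y$ and $R$, such that for $t\geqslant t_0$ the word $0^tw_*$ is admissible, sends $y$ into $\bB_{j-1}^+$, and satisfies
\[
\|c_{0^tw_*}(y)-\xi_*\|\leqslant1,\qquad-0.992\leqslant\frac{\mu(t+1)}{\mu(t)}\leqslant-0.988 .
\]
The numbers $\theta(t)=-\mu(t)\ell(\xi)/\ell(\xi_*)$ alternate in sign and tend to zero. For large $R$, their modulus exceeds one at $t_0$ and at $t_0+1$. So there is $t$, bounded in terms of $R$, with $1\leqslant\theta(t)\leqslant1.025$.

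Let $X=|\mu(t)|(R+1)$. Then $X\geqslant|\ell(\xi_*)|>200(K+1)$. In the last coordinate $\xi'$ of $G_{0^tw_*}(y,\xi)$, the kick almost cancels the central part of $\xi$:
\[
|\ell(\xi')|\leqslant(0.025+\varepsilon)X+1\leqslant0.04X,\qquad\|\xi'\|\leqslant4X .
\]
Also $|\mu(t)|<1$ for large $R$. Append blocks, forming a word $w'$, until the total multiplier first has modulus at least two. Then $|\mu(t)\mu_{w'}|\leqslant7$. By \eqref{e.chain}, the new last coordinate has norm at most
\[
|\mu_{w'}|(0.04X+4\varepsilon X+2K)\leqslant0.06\cdot7(R+1)\leqslant R .
\]
So the state is in $\bB_j$. Finally, append zeros until the modulus of the multiplier lies in $[2,3]$. The state stays in $\bB_j$, and the total length is bounded in terms of $R$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.jets}}
Work at the last level, and let $L$ be the bound for the length of its blocks. For $i\geqslant1$, the word ${+}0^{iL}$ sends $o$ into the box $\bB$ of that level. Continue it by infinitely many blocks. Every block contains a nonzero symbol. So the runs of zeros are bounded, and different values of $i$ give different words. The states at the ends of blocks are in $\bB$ and the blocks have bounded length, which gives (a). Lemma~\ref{l.rank} gives (b). For (c), stop at the end of a block and continue with blocks of level $0$. \qed

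\section{Persistent cycles and tangencies}\label{s.links}

A \emph{link} from $O$ to $O'$ over a set of parameters is the orbit of a smooth family of points of $W^u(O_a)\cap W^s(O'_a)$ other than the saddles. Links are \emph{distinct} if their orbits are different for every parameter.

\subsection{Closing the cycles}

\begin{prop}\label{p.links}
Consider a smooth family in $\mathscr V$, an interior parameter $b$, $N\geqslant1$, and $\eta>0$. For every small $\rho>0$ there is an $\eta$-perturbation, supported over $|a-b|<\rho$, that has $N$ distinct links from $P$ to $Q$ over $|a-b|\leqslant(1-\eta)\rho$. It does not change the maps near $P$, $Q$, and the orbits of the arcs $Z_i$.
\end{prop}

\begin{proof}
Take $N$ words from Proposition~\ref{p.jets} and an integer $l$ larger than all their runs of zeros. Put $0^l$ in front of each word. Properties (a)--(c) persist, as $G_0\varphi_Q=\varphi_Q$. Let $\omega$ be one of the resulting words.

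\smallskip
\noindent\emph{Step 1: a flat splitting function.}
We look for a backward orbit $(v_t,s_t)_{t\geqslant0}$ with itinerary $\omega$ that starts on a translate of $\varphi_Q$:
\begin{equation}\label{e.seq}
v_0=\varphi_Q(a,s_0)+\tau e,\quad v_t=A_{\omega_t}(a,v_{t-1},s_t),\quad s_{t-1}=H_{\omega_t}(a,v_{t-1},s_t).
\end{equation}
The unknowns are $\tau\in\R$ and a bounded sequence. Let $\psi_t$ be the map in \eqref{e.G} at the step $t$. For $a=b$ there is a solution with $\tau=0$, given by $v_t=\varphi_t(s_t)$ and $s_{t-1}=\psi_t(s_t)$.

We claim that the linearisation of \eqref{e.seq} at this solution is invertible on $\R\times\ell^\infty$. Put $\zeta_t=\dot v_t-D\varphi_t\,\dot s_t$. Up to forcing terms, the linearised equations are
\[
\zeta_0=\dot\tau e,\qquad\zeta_t=\mathsf M_t\zeta_{t-1},\qquad\dot s_{t-1}=O(\delta)\dot s_t+O(\delta)\zeta_{t-1},
\]
with $\mathsf M_t$ as in \eqref{e.L}. By Lemma~\ref{l.rank}, $\mathsf M_t\cdots\mathsf M_1e=\tilde\mu_t\hat e_t$, where $\hat e_t=(O(\delta),1)$ and $\tilde\mu_t$ is comparable to $\mu_{\omega_1\dots\omega_t}$. Writing $\zeta_t=x_t\hat e_t+(u_t,0)$, we get, again up to forcing terms,
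\[
u_t=O(\delta)u_{t-1},\qquad x_t=(\tilde\mu_t/\tilde\mu_{t-1})\,x_{t-1}+O(\delta)u_{t-1}.
\]
The first equation determines a bounded sequence $(u_t)$. By (b), the second has a unique bounded solution, and this determines $\dot\tau$. The equation for $(\dot s_t)$ is then solved by contraction. This proves the claim, with a bound that depends only on the constants in (b).

The implicit function theorem gives a smooth solution of \eqref{e.seq} near $b$. By (a), and as $\partial_s\psi_t=O(\delta)$, the equations $s_{t-1}=\psi_t(a,s_t)$ have a solution in $r$-jets at $b$ with coefficients bounded in $t$. The Taylor polynomials of $s_t$ and $\varphi_t(a,s_t)$ solve \eqref{e.seq} with $\tau=0$, up to an error $O(|a-b|^{r+1})$ in $\ell^\infty$. Therefore
\begin{equation}\label{e.flat}
\tau(a)=O(|a-b|^{r+1}).
\end{equation}

\smallskip
\noindent\emph{Step 2: reaching $W^u(P)$.}
Replace $\omega$ after a large time $t_0$ by symbols $\pm$, as in (c). The corresponding solutions of \eqref{e.seq} are defined on a fixed ball around $b$, with uniform $C^{r+1}$ bounds. As $t_0\to\infty$, every coordinatewise limit of them solves the system for $\omega$. By local uniqueness, their splitting functions converge to $\tau$ pointwise, and hence in $C^r$.

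Fix $t_0$. Consider graphs over $u\in[-1,1]$ with $|x|\leqslant\frac32$, $|s|\leqslant1$, and slope at most one. By \textbf{(C1)}, the forward graph transforms along the branches $\pm$ preserve this class and contract the $C^0$ distance by $\frac56+O(\delta)$. Each derivative in $(a,u)$ is contracted at least as much, up to terms involving lower derivatives.

Push $\gamma_P$ forward along the symbols in the positions $t,t-1,\dots,t_0+1$. The same transforms send the horizontal segment through $(v_t,s_t)$ to a curve through $(v_{t_0},s_{t_0})$. So, as $t\to\infty$, the images of $\gamma_P$ converge smoothly in $(a,u)$ to a curve through $(v_{t_0},s_{t_0})$.

The cone $|\dot x|,|\dot s|\leqslant|\dot u|$ is invariant along all three branches. Hence the $t_0$-th iterate of the limit curve is transverse at $(v_0,s_0)$ to the hypersurface formed by the translates $\varphi_Q+\tau e$. We conclude that there are smooth families of points
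\[
Y(a)\in W^u(P_a)\cap\big(\varphi_Q(a,\cdot)+\tau'(a)e\big),
\]
defined on a fixed ball, with $(Y,\tau')$ arbitrarily $C^r$ close to $((v_0,s_0),\tau)$. The past of $Y(a)$ follows an initial segment of $\omega$, then symbols $\pm$, and then the past of $\gamma_P$.

\smallskip
\noindent\emph{Step 3: the perturbation.}
The $N$ words give $N$ different points $(v_0,s_0)(b)$. Take disjoint small balls around them such that, for $a$ near $b$, every point of these balls has its first $l$ preimages in $D_0$ and the next one in $D_+$. By the choice of $l$ and by \textbf{(C3)}, the negative iterates of the points $Y(a)$ avoid these balls. So do the positive iterates of the points of $\varphi_Q$ that lie in the balls. By \textbf{(C4)}, so do the orbits of the arcs $Z_i$.

In each ball let $\Theta_a(z)=z+\chi(z)\chi_1((a-b)/\rho)\,\tau'(a)e$. Here $\chi$ is a bump function equal to one near the centre, and $\chi_1$ is supported in the open unit ball and equals one on the ball of radius $1-\eta$. For $|a-b|\leqslant(1-\eta)\rho$, the points $Y(a)$ define distinct links of $f_a\circ\Theta_a^{-1}$. By \eqref{e.flat}, the size of the perturbation is $O(\rho)+O(\rho^{-r}\|\tau'-\tau\|_{C^r})$. We choose $\rho$ first and then $\tau'$.
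\end{proof}

\subsection{Links of prescribed type}
A family is \emph{linearised} if there are smooth families of charts at $P$ and $Q$ in which it is given by diagonal matrices $\Lambda_P(a)$ and $\Lambda_Q(a)$, with entries of decreasing moduli. This property survives perturbations away from the saddles, after shrinking the charts.

In these charts, the local invariant manifolds are coordinate subspaces and the flags $F^u$, $F^s$ are coordinate flags. A link from $O$ to $O'$ has an \emph{exit point} $y^-\in W^u_\loc(O)$, an \emph{entry point} $y^+\in W^s_\loc(O')$, and a \emph{transition} $T$. The latter is the germ of the iterate of $f_a$ that sends $y^-$ to $y^+$. The $d_j$ are the leading principal minors of $DT(y^-)$. On $Z_0$, the conjugacy equations show that $\log|\det DT|-J$ depends only on $a$.

Finitely many distinct links accumulate only on the saddles. So we can perturb near each entry point independently. A link from $P$ to $P$ of type $1$ is \emph{nondegenerate} if
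\begin{equation}\label{e.nd}
\partial_1^2T_1(y^-)\neq0\qquad\text{and}\qquad\partial_1\log|\det DT|(y^-)\neq0 .
\end{equation}

\begin{lem}\label{l.types}
Consider a linearised family with $N$ distinct links from $P$ to $Q$. One can achieve that each of them is replaced, as we choose, by a link from $P$ to $Q$ of type $0$ or by a link from $P$ to $P$ of any type $i\geqslant1$. The new links are distinct, and those of type $1$ are nondegenerate. The maps do not change near the saddles and the orbits of the arcs $Z_i$.
\end{lem}

\begin{proof}
Compose with a small linear map centred at $y^+$. For each $a$, almost every choice gives type $0$. By Fubini's theorem, type $0$ can be achieved for all the links.

Let $T$ be the transition of one of them. Let $T^i$ be the transition from $Q$ to $P$ near the point of type $i$ of $Z_i$. By \textbf{(C4)}, the equations $T^i_1(y)=0$ and $d_i(y)=0$ have a regular solution $y$ in the two-dimensional manifold $W^u_\loc(Q)$.

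For large $l$, compose with the small translation that sends $y^+$ to $y^++\Lambda_Q^{-l}y$. After $l$ iterates the orbit is at $y'=y+\Lambda_Q^ly^+$. It is homoclinic to $P$ if $T^i_1(y')=0$, and then its transition has derivative $DT^i(y')\Lambda_Q^lDT(y^-)$. Divide the $j$-th leading minor of this matrix by that of $\Lambda_Q^l$. By the Cauchy--Binet formula, the quotient converges smoothly in $(a,y)$ to the product of the $j$-th leading minors of $DT^i(y)$ and $DT(y^-)$. Hence the implicit function theorem provides $y=y_l(a)$ giving a homoclinic link of type $i$. This link stays close to the original link and to the orbit of $Z_i$, so it avoids the supports of the other perturbations.

Finally, for a link of type $1$, compose at the entry point with the identity plus a small quadratic map. For each $a$, both quantities in \eqref{e.nd} are nonconstant affine functions of this quadratic map. We use Fubini's theorem again.
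\end{proof}

\section{Return maps}\label{s.return}

Throughout this section the family is linearised. A periodic point is \emph{$r$-flat} if its return map has the same $r$-jet as the identity. We construct such points by following a long list of links.

\subsection{Jets}
Let $\mathbf S$ be the group of $r$-jets at $0$ of volume-preserving maps of $\R^n$ that fix $0$. Let $\mathbf E$ be the group of pairs $(F,\phi)$, where $F\in\mathbf S$ and $\phi$ is the $(r-1)$-jet of a function vanishing at $0$, with the product
\[
(F,\phi)(F',\phi')=(F\circ F',\ \phi\circ F'+\phi').
\]
The second entry will record a very small logarithmic Jacobian, after magnification. We regard $\SL=\SL(\R)$ as a subgroup of $\mathbf E$, and set
\[
\fh(c,c')=\big(\xi\mapsto\xi+c\,\xi_1^2e_2,\ \ c'\xi_1\big).
\]
A \emph{gate} of length $l$ is a product of $2l$ unipotent triangular matrices, alternately lower and upper. The next lemma is proved in Section~\ref{s.app}.

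\begin{lem}\label{l.Lie}
There are $\nu,l\geqslant1$, depending only on $n$ and $r$, with the following property. Let $\Delta\in\SL$ and let $c_j,c_j'$ be nonzero numbers. Then the product
\[
\Delta\,K_\nu\,\fh(c_\nu,c_\nu')\,K_{\nu-1}\cdots K_1\,\fh(c_1,c_1')\,K_0\in\mathbf E,
\]
as a function of the triangular factors of the gates $K_0,\dots,K_\nu$ of length $l$, is a submersion at some preimage of the identity.
\end{lem}

\subsection{Schedules}
A \emph{schedule} at a parameter $b$ is a cyclic list, indexed by $t$ modulo $N$, in which the link $t$ is followed by a passage near a saddle $O_t$. Each link is specified only by its kind: from $P$ to $Q$ or from $Q$ to $P$ of type $0$, or from $P$ to $P$ of type $i\geqslant1$. The list carries the following data.
\begin{itemize}
\item Each passage has a length $\lambda_t>0$ and a permutation $\sigma_t$. If the link $t$ has type $0$, then $\sigma_t=\sigma_{t-1}$. If it has type $i\geqslant1$, then $\sigma_t=(i\ \ i{+}1)\circ\sigma_{t-1}$.
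\item Each link has a \emph{size} $\beta_t\in\R^n$. We require $\beta_{t+1,j}=\beta_{t,j}+\lambda_t\,\bp_{\sigma_t(j)}(b)$ if $O_t=P$, and the same relation with $\bq$ if $O_t=Q$.
\end{itemize}
The vector $\beta_t$ will describe the logarithms of the sides of a box, whose $j$-th side follows the eigendirection $\sigma_t(j)$. Consider the convex open set and the boundary point
\[
\mathcal D=\{\beta\colon\max\beta<-2,\ \ 2\max\beta-\min\beta<0\},\qquad\beta^*=(-2,-4,-3,\dots,-3).
\]
A link $t$ is \emph{special} if it has type $1$, $\beta_t=\beta^*$, and $\sigma_{t-1}=\id$. It is a \emph{lower} (\emph{upper}) \emph{control} if the coordinates of $\beta_t$ are strictly decreasing (increasing).

\begin{lem}\label{l.schedule}
For every parameter $b_0$ there is a schedule with $\nu$ special links whose other links have sizes in $\mathcal D$. In the order $t=1,\dots,N$, there are $2l$ alternating lower and upper controls before the first special link and after each special link. The schedule visits $Q$. The same list works for all $b$ near $b_0$, with lengths and sizes depending continuously on $b$.
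\end{lem}

\begin{proof}
The permutations of $\bp$ and $\bq$ positively span $\R^n$. Indeed, suppose that a linear form is nonnegative on all of them. Averaging over the permutations and using $\sum\bp_j<0<\sum\bq_j$, we see that its coefficients have sum zero. So it vanishes on all permutations of $\bp$. As the entries of $\bp$ are distinct, the form is zero.

Call \emph{tour} a list that starts and ends with passages at $P$, with prescribed permutations, and contains passages at both saddles with every permutation. Tours exist because adjacent transpositions generate the symmetric group. By the first paragraph, positive lengths can be chosen so that a tour changes the size by any given vector. Dividing the lengths by a large integer and repeating the tour, we can follow any segment of $\mathcal D$ as closely as we wish and arrive exactly at its end. A short tour with zero displacement changes the permutation at will. Consecutive passages at $P$ are merged.

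Near $(-10,\dots,-10)\in\mathcal D$ there are sizes with decreasing and with increasing coordinates, which provide the controls. Let $\bp'$ be $\bp$ with its first two entries interchanged. Since $\bp_1>0>\bp_2$, both $\beta^*-\lambda\bp$ and $\beta^*+\lambda\bp'$ lie in $\mathcal D$ for small $\lambda>0$. So special links can be inserted, and the path can be closed.

Between two consecutive special links, the displacement is a surjective linear function of the lengths. Hence the lengths can be corrected continuously for $b$ near $b_0$.
\end{proof}

\subsection{Flat periodic points}
Let $B$ be a small closed ball on which Lemma~\ref{l.schedule} holds. Assume that the links of the schedule starting at $P$ are realised over $B$ by distinct links of the family, and that the special ones are nondegenerate.

We realise the links from $Q$ to $P$ by different points of $Z_0$. One of them is \emph{movable}: its position $x$ ranges over a subarc on which the range of $J$ has length greater than $|\sum\bp_j|+2$. The others are fixed outside this subarc.

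\begin{prop}\label{p.flat}
There are $\rho,c>0$ such that the following holds for every large $m$ and every cube $\{|a-b|\leqslant\rho/m\}\subset B$. Over this cube, there is a perturbation of size $O(e^{-cm})$, uniformly in $b$, that has a smooth family of $r$-flat periodic points.
\end{prop}

\begin{proof}
Write $a=b+\alpha/m$ with $|\alpha|\leqslant\rho\leqslant1$. We call a function of $(\alpha,x)$ \emph{bounded} if its derivatives up to order $r+1$ are bounded independently of $m$ and $b$. We write $\fE$ for terms for which these derivatives are exponentially small in $m$. A \emph{unit} is a bounded scalar function with bounded reciprocal. Returning from $\alpha$ to $a$ costs only powers of $m$.

\smallskip
\noindent\emph{Step 1: the periodic orbit.}
Take integers $m_t=m\lambda_t(b)+O(1)$ and let $\Lambda_t=\Lambda_{O_t}(a)^{m_t}$. Let $y_t^\pm$ and $T_t$ be the entry point, exit point, and transition of the link $t$. The passage $t$ will start at
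\[
z_t=y_t^++\Lambda_t^{-1}y_{t+1}^-=y_t^++\fE
\]
and end at $\Lambda_tz_t=y_{t+1}^-+\fE$.

We compose $f_a$ with affine maps $\Psi_t=\id+\fE$, cut off in small balls of fixed radius around the points $y_t^+$, such that $\Psi_tT_t(\Lambda_{t-1}z_{t-1})=z_t$. For large $m$ this gives a periodic orbit that visits each ball once. It remains to choose $x$ and the linear parts of the maps $\Psi_t$.

\smallskip
\noindent\emph{Step 2: adapted frames.}
Gaussian elimination gives a smooth factorisation $DT_t(y_t^-)=\sL_tE_t\sU_t$. Here $\sL_t$ is lower triangular, $\sU_t$ is upper unipotent, and $E_t$ is the identity for type $0$ and the matrix of $(i\ \ i{+}1)$ for type $i$. In the latter case one eliminates with a $2\times2$ pivot block. We claim that
\begin{equation}\label{e.frames}
\sU_{t+1}\Lambda_t\sL_t=(\mathrm{Id}+\fE)\,\Lambda_t\mathsf D_t\,(\mathrm{Id}+\fE),
\end{equation}
where $\mathsf D_t$ is diagonal and equals the diagonal part of $\sL_t$ up to $\fE$.

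We may assume that $\sL_t$ is unipotent. Write $\Lambda_t=\Lambda'\Lambda''$ with $\Lambda'=|\Lambda_t|^{1/2}$. The left-hand side is
\[
\Lambda'\,(\Lambda'^{-1}\sU_{t+1}\Lambda')(\Lambda''\sL_t\Lambda''^{-1})\,\Lambda'',
\]
and both brackets are $\mathrm{Id}+\fE$. Factor their product as lower unipotent, diagonal, and upper unipotent. Move the lower factor to the left of $\Lambda'$ and the upper one to the right of $\Lambda''$. This only decreases their off-diagonal entries, and the claim follows.

By \eqref{e.frames}, there are $\tilde\sL_t=\sL_t+\fE$ and $\tilde\sU_t=\sU_t+\fE$ with $\tilde\sU_{t+1}\Lambda_t\tilde\sL_t=\Lambda_t\mathsf D_t$. Choose $D\Psi_t=\mathrm{Id}+\fE$ so that the derivative of $\Psi_tT_t$ along the orbit is exactly $\tilde\sL_tE_t\tilde\sU_t$.

\smallskip
\noindent\emph{Step 3: rescaling.}
Define matrices $\Pi_0,\dots,\Pi_N$ by
\[
\Pi_0e_j=e^{m\beta_{0,j}}e_{\sigma_0(j)},\qquad\Pi_t=E_t\Lambda_{t-1}\mathsf D_{t-1}\Pi_{t-1}.
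\]
By the definition of a schedule, $\Pi_te_j$ is a unit times $e^{m\beta_{t,j}}e_{\sigma_t(j)}$. In particular, $\Delta=\Pi_0^{-1}\Pi_N$ is a diagonal matrix of units.

Near $z_t$ we use the coordinates $z=z_t+\tilde\sL_t\Pi_t\xi$. The return map becomes $\Delta\circ R_N\circ\dots\circ R_1$, where
\begin{equation}\label{e.R}
R_t(\xi)=\Pi_t^{-1}\tilde\sL_t^{-1}\Big[\Psi_tT_t\big(\Lambda_{t-1}z_{t-1}+\tilde\sU_t^{-1}E_t^{-1}\Pi_t\xi\big)-z_t\Big]
\end{equation}
has linear part $\mathrm{Id}$.

The coefficient of $\xi^\gamma$ in the $j$-th component of $R_t$ is a bounded function times $e^{m(\langle\gamma,\beta_t\rangle-\beta_{t,j})}$. The coefficient of $\xi^\gamma$ in $\log\det DR_t$ is a bounded function times $e^{m\langle\gamma,\beta_t\rangle}$. Thus, if $\beta_t\in\mathcal D$, we have as jets
\begin{equation}\label{e.ord}
R_t=\id+\fE,\qquad e^{2m}\log\det DR_t=\fE .
\end{equation}

At a special link only two terms survive. In $R_t$ it is the one with $\gamma=2e_1$ and $j=2$. In $e^{2m}\log\det DR_t$ it is the one with $\gamma=e_1$. Now $\sU_te_1=e_1$, $\sigma_{t-1}(1)=\sigma_t(2)=1$, and $\sL_t$ is lower triangular. So, up to $\fE$, these two coefficients are units times the two quantities in \eqref{e.nd}. Hence there are units $c_t,c_t'$ with
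\begin{equation}\label{e.sp}
\big(R_t,\ e^{2m}\log\det DR_t\big)=\fh(c_t,c_t')+\fE .
\end{equation}

\smallskip
\noindent\emph{Step 4: the determinant.}
As $f$ preserves orientation along the orbit, $\det\Delta>0$. Moreover,
\[
\log\det\Delta=\sum_t\log|\det\Lambda_t|+\sum_t\log|\det DT_t(y_t^-)|+\fE=\Xi(\alpha)+J(a,x)+\fE,
\]
where $\Xi$ is bounded. Adding one iterate to a passage at $P$ changes $\Xi(0)$ by $\sum\bp_j(b)$. So, after changing one $m_t$ by a bounded amount, $-\Xi(0)$ lies in the range of $J(b,\cdot)$ on the movable subarc, at distance at least one from the ends of this range.

By \textbf{(C5)}, if $\rho$ is small there is a bounded function $x(\alpha)$ for which $\det\Delta=1$. We fix it from now on.

\smallskip
\noindent\emph{Step 5: the remaining coefficients.}
Let $t$ be a lower control and $K$ a lower unipotent matrix in a bounded set. The coordinates of $\beta_t$ decrease strictly, so $\Pi_tK\Pi_t^{-1}=\mathrm{Id}+\fE$. Therefore a further change of $D\Psi_t$ of size $\fE$ replaces $R_t$ by $K\circ R_t$, without moving the orbit. The same holds for upper controls and upper unipotent matrices.

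Let $\kappa$ denote the entries of all these matrices, and let $F$ be the $r$-jet of the resulting return map. Note that $\det DF(0)=1$. Fix a smooth retraction $\pi$ onto $\mathbf S$ of a neighbourhood of $\mathbf S$ in the space of $r$-jets. Then $F=\id$ if and only if
\begin{equation}\label{e.final}
\big(\pi(F),\ e^{2m}\log\det DF\big)=(\id,0)\quad\text{in }\mathbf E .
\end{equation}
By \eqref{e.ord}, \eqref{e.sp}, and the chain rule, the left-hand side equals the product in Lemma~\ref{l.Lie} up to $\fE$. This also holds with derivatives in $\kappa$, for $\kappa$ in any bounded set.

The data $\theta=(\Delta,(c_t,c_t'))$ of that product lie in a compact set independent of $m$ and $b$, and vary by $O(\rho)$ over the cube. For each $\theta_0$ in this compact set, Lemma~\ref{l.Lie} gives a point $\kappa_0$ at which the product is a submersion and equals the identity. Restrict $\kappa$ to an affine subspace through $\kappa_0$ on which the product is a local diffeomorphism. The implicit function theorem then solves \eqref{e.final} for $\theta$ near $\theta_0$ and large $m$.

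Finitely many of these neighbourhoods cover the compact set. If $\rho$ is small, the data of each cube lie in one of them. We obtain a smooth solution $\kappa(\alpha)$ with uniformly bounded derivatives up to order $r$. So the maps $\Psi_t$ are exponentially close to the identity, and the periodic point $z_0$ is $r$-flat.
\end{proof}

\section{Proof of Theorems~\ref{t.A} and \ref{t.C}}\label{s.proofs}

\subsection{Proof of Theorem~\ref{t.C}}
We achieve four properties in turn, in the sense of Terminology~\ref{term}.

\smallskip
\noindent\emph{Linearisation.}
By a local perturbation, multiply the multipliers of $P$ and $Q$ by constants close to one. By Fubini's theorem, for almost every choice both saddles are nonresonant at almost every parameter. A smooth family of hyperbolic germs is, near a nonresonant parameter, conjugate to its linear part by a family of charts of any prescribed finite smoothness \cite{IY}. Take $C^{r+1}$ charts, approximate them by smooth ones, and redefine the maps near the saddles to be linear in the new charts. Thus linearisation can be achieved.

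\smallskip
\noindent\emph{Links.}
For each interior parameter $b_0$, Lemma~\ref{l.schedule} gives a schedule valid near $b_0$. Apply Proposition~\ref{p.links} at $b_0$ with the number of links of this schedule. It holds for arbitrarily small balls, so Vitali's theorem shows that the existence of these links can be achieved. Lemma~\ref{l.types} gives them the required kinds. These perturbations do not change $\bp$ and $\bq$. So the hypotheses of Proposition~\ref{p.flat} can be achieved.

\smallskip
\noindent\emph{Flat points.}
For large $m$, disjoint cubes of radius $\rho/m$ fill all but a small proportion of the ball $B$. Apply Proposition~\ref{p.flat} over each cube, and cut off the perturbation in a margin of small fixed relative width. The cut-offs cost a factor $O(m^r)$, and $m^re^{-cm}\to0$. Hence a smooth family of $r$-flat periodic points can be achieved.

\smallskip
\noindent\emph{Spots.}
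Let $F_a$ be the return map in coordinates centred at the $r$-flat point. All derivatives of $F_a^{-1}-\id$ in $(a,z)$ of order at most $r$ vanish on $\{z=0\}$. Let $\chi$ be a bump function equal to one near $0$. Then
\[
\Theta_a=\id+\chi(z/\varrho)\,(F_a^{-1}-\id)
\]
tends to the identity in $C^r$ as $\varrho\to0$. For small $\varrho$, the return map of $f_a\circ\Theta_a$ is the identity near $0$. This gives a periodic spot. Filling the final sets of parameters by cubes completes the proof. \qed

\subsection{Proof of Theorem~\ref{t.A}}\label{ss.A}
We use the following result.

\begin{thm}[Turaev {\cite[Theorem 1]{Tur}}]\label{t.Tur}
Let $n\geqslant2$ and $1\leqslant R<\infty$. For a dense set of maps $F\in\mathscr E^R$, there are diffeomorphisms of $\R^n$, equal to the identity outside any given ball and arbitrarily $C^R$ close to the identity, that have $F$ as a renormalised iterate.
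\end{thm}

Let $2\leqslant r\leqslant\infty$, let $\mathscr O\subset\mathscr E^r$ be open and nonempty, and let $j\geqslant1$. The set $\mathscr U$ of diffeomorphisms with a renormalised iterate in $\mathscr O$ is $C^r$ open. Let $\mathscr R(\mathscr O,j)$ be the set of families in $\mathscr V$ for which $\{a\colon f_a\notin\mathscr U\}$ has measure less than $1/j$. It is open, by inner regularity of the measure and compactness. We claim that it is dense.

Smooth families are dense, so we start with one. Let $R=r$ if $r$ is finite. Otherwise take $R$ arbitrarily large, and such that $\mathscr O$ contains a nonempty $C^R$ open set of smooth embeddings. By Theorem~\ref{t.C}, after a $C^R$ small perturbation there are periodic spots over finitely many disjoint cubes that cover $I$ up to measure less than $1/j$.

By Theorem~\ref{t.Tur} and smoothing, there is a smooth diffeomorphism $G$, supported in $\frac12\mathbb B$ and arbitrarily $C^R$ close to the identity, with a renormalised iterate in $\mathscr O$ given by a smooth $\iota$. We may assume that $\iota(\R^n)\subset\mathbb B$. For this, compose $\iota$ with an embedding of $\R^n$ into $\mathbb B$ that is the identity on $\frac12\mathbb B$, and note that this embedding commutes with $G$.

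Over each cube, transport $G$ to the spot and compose $f_a$ with it, cutting off near the boundary of the cube. Outside this margin, the return map to the spot is $G$, so the new diffeomorphism is in $\mathscr U$. This proves the claim.

The intersection of the sets $\mathscr R(\mathscr O,j)$, over all $j$ and all $\mathscr O$ in a countable base of $\mathscr E^r$, is residual. Almost every member of a family in this intersection is $C^r$ universal. This proves Theorem~\ref{t.A}, and Corollary~\ref{c.B} follows. \qed

\section{Appendix: Products of jets. Proof of Lemma~\ref{l.Lie}}\label{s.app}

The Lie algebra of $\mathbf E$ is the semidirect sum of the divergence-free polynomial vector fields of degrees $1,\dots,r$ and the polynomials of degrees $1,\dots,r-1$. We first check that it is generated by $\mathfrak{sl}_n$, the field $X=\xi_1^2\partial_2$, and the function $\xi_1$.

The homogeneous divergence-free fields of degree $d$ are spanned by the $\SL$-conjugates of $\xi_1^d\partial_2$, see \cite{And}. So the generated subalgebra contains all the quadratic ones. As $n\geqslant3$, the identity
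\[
[\xi_1^d\partial_3,\ \xi_1\xi_3\partial_2]=\xi_1^{d+1}\partial_2
\]
gives all degrees by induction. Applying $\xi_2^d\partial_1$ to $\xi_1$ gives $\xi_2^d$. Powers of linear forms span the homogeneous polynomials, so we get all the functions.

Let $\fh=\fh(1,1)$, and let $\mathcal S$ be the set of all products $K_\nu\fh\cdots\fh K_0$ with $\nu\geqslant0$ and $K_i\in\SL$. Conjugating $\fh$ by $\mathrm{diag}(t_1,\dots,t_n)$ gives $\fh(t_2/t_1^2,1/t_1)$. Since $n\geqslant3$, every $\fh(c,c')$ with $cc'\neq0$ is conjugate to $\fh$ by an element of $\SL$. In particular, this holds for $\fh^{-1}=\fh(-1,-1)$. So $\mathcal S$ is a group, and it contains the abelian group of all the elements $\fh(c,c')$.

For a product $g$, let $W_g$ be the image of the differential with respect to $(K_0,\dots,K_\nu)$, translated on the right to the Lie algebra. It contains $\mathfrak{sl}_n$, and concatenation of products gives
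\[
W_{gg'}=W_g+\mathrm{Ad}_gW_{g'}.
\]
Choose a product for which $W=W_g$ has maximal dimension. After appending a product equal to its inverse, we may assume that its value is the identity. For any product $g'$, the space $W_{gg'g}$ contains $W+\mathrm{Ad}_{g'}W$. By maximality, $\mathrm{Ad}_{g'}W=W$.

Hence $W$ is invariant under brackets with $\mathfrak{sl}_n$, $X$, and $\xi_1$. Both $X$ and $\xi_1$ are eigenvectors, with nonzero eigenvalues, of diagonal elements of $\mathfrak{sl}_n\subset W$. So they belong to $W$, and $W$ is the whole Lie algebra. This fixes $\nu$. The matrix $\Delta$ and the conjugations between $\fh(c_j,c_j')$ and $\fh$ can be absorbed into the matrices $K_i$. So the lemma holds when the $K_i$ are free in $\SL$.

Finally, Gaussian elimination shows that the gates of some length $l_0$ cover $\SL$. By Sard's theorem, their product map is a submersion at some point. Multiplying by a second gate, we see that every element of $\SL$ has a preimage at which the product map for gates of length $l=2l_0$ is a submersion. The lemma follows. \qed

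\begin{thebibliography}{99}

\bibitem{And} E. Anders\'en, \emph{Volume-preserving automorphisms of $\mathbb C^n$}, Complex Variables Theory Appl. 14 (1990).

\bibitem{AST} M. Asaoka, K. Shinohara, and D. Turaev, \emph{Degenerate behavior in non-hyperbolic semigroup actions on the interval: fast growth of periodic points and universal dynamics}, Math. Ann. 368 (2017).

\bibitem{BDP} P. G. Barrientos, L. J. D\'iaz, and S. A. P\'erez, \emph{Homoclinic tangencies leading to robust heterodimensional cycles}, arXiv:2112.05205.

\bibitem{BR} P. G. Barrientos and A. Raibekas, \emph{Berger domains and Kolmogorov typicality of infinitely many invariant circles}, arXiv:2102.07962.

\bibitem{BRo} P. G. Barrientos and J. D. Rojas, \emph{Typical coexistence of infinitely many strange attractors}, arXiv:2102.08316.

\bibitem{Ber16} P. Berger, \emph{Generic family with robustly infinitely many sinks}, Invent. Math. 205 (2016).

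\bibitem{Ber17} P. Berger, \emph{Emergence and non-typicality of the finiteness of the attractors in many topologies}, Proc. Steklov Inst. Math. 297 (2017).

\bibitem{Ber20} P. Berger, \emph{Complexities of differentiable dynamical systems}, J. Math. Phys. 61 (2020), arXiv:1910.11635.

\bibitem{BCP17} P. Berger, S. Crovisier, and E. Pujals, \emph{Iterated functions systems, blenders, and parablenders}, in Recent developments in fractals and related fields, Birkh\"auser, 2017.

\bibitem{BCP21} P. Berger, S. Crovisier, and E. Pujals, \emph{Germ-typicality of the coexistence of infinitely many sinks}, arXiv:2103.16697.

\bibitem{BD96} C. Bonatti and L. J. D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. 143 (1996).

\bibitem{BD03} C. Bonatti and L. J. D\'iaz, \emph{On maximal transitive sets of generic diffeomorphisms}, Publ. Math. IH\'ES 96 (2003).

\bibitem{BDPu} C. Bonatti, L. J. D\'iaz, and E. Pujals, \emph{A $C^1$-generic dichotomy for diffeomorphisms: weak forms of hyperbolicity or infinitely many sinks or sources}, Ann. of Math. 158 (2003).

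\bibitem{GTS} S. Gonchenko, D. Turaev, and L. Shilnikov, \emph{Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps}, Nonlinearity 20 (2007).

\bibitem{IY} Yu. Ilyashenko and S. Yakovenko, \emph{Finitely-smooth normal forms of local families of diffeomorphisms and vector fields}, Russian Math. Surveys 46 (1991).

\bibitem{MT} D. Mints and D. Turaev, \emph{High order tangencies, paratangencies, and universal dynamics}, arXiv:2611.29561.

\bibitem{New} S. Newhouse, \emph{Diffeomorphisms with infinitely many sinks}, Topology 13 (1974).

\bibitem{Palais} R. Palais, \emph{Extending diffeomorphisms}, Proc. Amer. Math. Soc. 11 (1960).

\bibitem{Pal} J. Palis, \emph{A global view of dynamics and a conjecture on the denseness of finitude of attractors}, Ast\'erisque 261 (2000).

\bibitem{PS} C. Pugh and M. Shub, \emph{Stable ergodicity and partial hyperbolicity}, in International Conference on Dynamical Systems (Montevideo, 1995), Longman, 1996.

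\bibitem{Tur} D. Turaev, \emph{Maps close to identity and universal maps in the Newhouse domain}, Comm. Math. Phys. 335 (2015).

\end{thebibliography}

\end{document}
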